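\documentclass[11pt,leqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=25mm,a4paper]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\bS}{\mathbf S}
\newcommand{\bJ}{\mathbb J}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cM}{\mathcal M}
\newcommand{\cP}{\mathcal P}
\newcommand{\cV}{\mathcal V}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\ddt}{\frac{\mathrm d}{\mathrm dt}}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\one}{\mathbf 1}

\title[The Vlasov--Poisson system around a massive body]{Secular asymptotics of the three dimensional Vlasov--Poisson system around a massive body}
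\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider a collisionless gas on bound orbits around a point mass, when the ratio $\eps$ of the mass of the gas to the central mass goes to zero. On times of order $1/\eps$ we prove that the Vlasov--Poisson system reduces to the orbit-averaged kinetic equation for Gauss rings used in stellar dynamics. The data are merely bounded, have no symmetry and need not be mixed along orbits. All eccentricities are allowed, the Newtonian interaction is not smoothed and the central body may recoil. Orbital elements converge at an algebraic rate, uniformly over the particles, and semi-major axes are almost conserved on times $o(\eps^{-14/13})$. For smooth well-prepared data we also obtain the optimal rate $\eps$ in the supremum norm. The proofs transfer to the Kepler problem the elimination procedure devised by Filbet and Rodrigues for strong magnetic fields, and combine it with a phase mixing estimate that requires no regularity.
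\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Near the black hole at the center of a galaxy, stars move on almost Keplerian ellipses. Their mutual attraction is weaker than the pull of the black hole by a factor $\eps$, the mass ratio, and hardly matters during one revolution. Over $1/\eps$ revolutions, however, it turns the ellipses and changes their eccentricities by amounts of order one. This slow, or secular, motion shapes the cluster.

The kinetic model of such a cluster is the Vlasov--Poisson system with a point mass, which on the secular time scale is a stiff problem in a six-dimensional phase space. The usual remedy goes back to \cite{Gauss}. Each star is replaced with a ring, its mass being spread along its ellipse in proportion to the time spent there. A closed kinetic equation for the distribution of rings is derived in \cite{ST1} by a formal multiple-scale expansion. It underlies the study of equilibria and instabilities of nuclear star clusters, and the kinetic theories of their relaxation \cite{ST2,FPM}.

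To the best of our knowledge, this equation has not been justified mathematically. With an attractive point mass, global weak solutions are constructed in \cite{CZW}. Their long-time behavior is understood in dispersive regimes, namely for a repulsive charge \cite{PWY} and for spherically symmetric data on hyperbolic orbits \cite{KW}. On bound orbits, linear phase mixing is studied in \cite{RS,CL}. The result closest to ours is the nonlinear theorem of \cite{CL}. It concerns smooth spherically symmetric data, supported away from circular and radial orbits, and holds up to time $\eps^{-1}(\log 1/\eps)^{-2}$. This stops short of the secular scale. Moreover, spherically symmetric solutions of the ring equation are stationary, so the secular dynamics cannot be seen in that class.

Three obstacles keep the problem out of reach of the classical averaging of ordinary differential equations \cite{SVM}. First, the perturbing field oscillates at the orbital frequencies of all the particles. These fill an interval, so every particle is in resonance with some others. Second, the interaction is singular, and rings cross. Third, angular momenta are not conserved, so orbits grazing the central body cannot be ruled out by an assumption on the data.

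We consider here general data on bound orbits, with semi-major axes in a compact subset of $(0,\infty)$. We prove
\begin{enumerate}
\item for bounded data, the validity of the ring equation on $[0,T/\eps]$ for every $T$, with an algebraic error bound, and the confinement of the gas up to times of order $\eps^{-14/13}$;
\item for smooth data that are constant along Kepler orbits, an error bound of the optimal order $\eps$ on the distribution function itself.
\end{enumerate}

The guiding idea comes from the derivation of the guiding-center approximation in \cite{FR}. There, one works on characteristics, in redundant variables for which the stiffest part of the motion is linear. Linearity allows one to write oscillating terms explicitly as time derivatives of small terms, without any canonical transformation. Estimates that are uniform over initial points are then turned into estimates on densities by pushing forward with the slow variables. The Kepler motion becomes linear in the spinor variables of \cite{KS}, and in these variables the same procedure runs uniformly up to collisions.

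By itself this procedure only handles slowly varying fields. To deal with resonances we prove that the oscillating part of the self-consistent field is small on average in time. Here it helps that, unlike the cyclotron frequency in a uniform field, the Kepler frequency varies from one orbit to the next. The estimate is a variant of the $L^2$ velocity averaging lemma of \cite{GLPS}. It needs no regularity, so we may restart it on successive time windows, whatever filamentation has developed in the meantime. We also borrow the uniformization of the Kepler flow from \cite{LS}, and the log-Lipschitz stability argument from \cite{Yudovich,Loeper}.

\section{Definitions and main results}\label{s:results}

We work in the frame of the central body, normalize its attraction and write the distribution of the gas as $\eps f$. With $r=|x|$, the system reads
\begin{equation}\label{eq:VP}
\partial_tf+v\cdot\nabla_xf+\Big(-\frac{x}{r^3}+\eps F[f(t)]\Big)\cdot\nabla_vf=0,\qquad (x,v)\in(\R^3\setminus\{0\})\times\R^3,
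\end{equation}
where, with $K(x)=-x/|x|^3$,
\[
F[f](x)=\gamma E[f](x)-\kappa E[f](0),\qquad E[f](x)=\int_{\R^6}K(x-y)f(y,v)\dd y\dd v .
\]
The constants $\gamma\in\{-1,1\}$ and $\kappa\ge0$ are fixed. A star cluster corresponds to $\gamma=\kappa=1$, the term in $\kappa$ accounting for the recoil of the black hole. The choice $\kappa=0$ gives a fixed center, and $\gamma=-1$ a plasma around a charge of opposite sign. The characteristic system is
\begin{equation}\label{eq:char}
\dot x=v,\qquad \dot v=-\frac{x}{r^3}+\eps F(t,x).
\end{equation}
We denote by $h=\frac12|v|^2-\frac1r$ the Kepler energy and by $\Psi_*\mu$ the push-forward of a measure $\mu$ by a map $\Psi$.

\begin{definition}\label{d:sol}
A solution to \eqref{eq:VP} on $[0,T_*]$ with datum $f_0$ is a family $f(t)$ of nonnegative, uniformly bounded functions such that
\begin{itemize}
\item $f(t)$ vanishes unless $h$ lies in some compact subset of $(-\infty,0)$ independent of $t$, and $E[f(t)](x)$ is continuous in $(t,x)$;
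\item for $f_0$-almost every $z$, System~\eqref{eq:char} with $F=F[f(t)]$ has a solution $Z(\cdot,z)$ on $[0,T_*]$ starting from $z$, and $f(t)=Z(t,\cdot)_*f_0$.
\end{itemize}
\end{definition}

By Lemma~\ref{l:field} below, the field of a solution is locally log-Lipschitz outside the origin. Hence characteristics are unique, their flow preserves the Lebesgue measure, $f$ is constant along them, and \eqref{eq:VP} holds in the sense of distributions.

\subsection{Slow variables and the ring equation}

On $\{h<0\}$ we introduce the semi-major axis, the angular momentum, the Laplace vector and two combinations of them,
\[
a=-\frac1{2h},\qquad L=x\wedge v,\qquad A=v\wedge L-\frac xr,\qquad e_\pm=-A\mp\frac{L}{\sqrt a}.
\]
The vectors $e_\pm$ have unit length, and our slow variable is
\[
I=(a,e_+,e_-)\in\cM:=(0,\infty)\times\bS^2\times\bS^2\subset\R^7 .
\]
The level sets of $I$ are the orbits of the Kepler flow $\Phi_t$, and their period is $2\pi a^{3/2}$. Radial orbits, for which $e_+=e_-$, are continued by reflection at the origin. It is classical that
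\[
m:=I_*(\mathrm dx\dd v)=\tfrac\pi4\sqrt a\dd a\dd e_+\dd e_- .
\]
We write $\av\varphi(I)$ for the time average of $\varphi(x,v)$ over the orbit $I$, and we identify a function $g$ on $\cM$ with $g\circ I$. Then $\av\cdot$ is the orthogonal projector of $L^2(\{h<0\})$ onto functions of $I$, and $I_*f=\av f\,m$.

With a bounded continuous force $E(x)$ we associate the vector field $\cV[E]=\av{E\cdot\nabla_vI}$ on $\cM$. In the slow time $\tau=\eps t$, the ring equation of \cite{ST1} is
\begin{equation}\label{eq:ring}
\partial_\tau g+\gamma\,\cV\big[E[g(\tau)]\big]\cdot\nabla_Ig=0 .
\end{equation}
In terms of $(a,L,A)$, its characteristics obey
\[
\frac{\mathrm da}{\mathrm d\tau}=0,\qquad
\frac{\mathrm dL}{\mathrm d\tau}=\gamma\av{x\wedge E[g]},\qquad
\frac{\mathrm dA}{\mathrm d\tau}=\gamma\av{E[g]\wedge L+v\wedge(x\wedge E[g])}.
\]
By a solution to \eqref{eq:ring} we mean a bounded, nonnegative, compactly supported $g$ with a continuous field, such that $g(\tau)m$ is the push-forward of $g(0)m$ by the characteristic flow $Y(\tau,\cdot)$.

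From now on we fix $0<a_0<a_1$ and $M>0$, and we set
\[
\cD_0=\{a_0\le a\le a_1\},\qquad \cD=\{a_0/2\le a\le 2a_1\}.
\]
The same letters are used on every space where $a$ is defined.

\begin{proposition}\label{p:ring}
If $0\le g_0\le M\one_{\cD_0}$, then \eqref{eq:ring} has a unique global solution starting from $g_0$. Its flow $Y$ preserves $a$ and $m$, so that $g(\tau)=g_0\circ Y(\tau,\cdot)^{-1}$.
\end{proposition}

\subsection{Secular asymptotics for general data}

Our main result is the following. As in \cite{FR}, $\dot W^{-1,1}$ denotes the dual of the space of Lipschitz functions.

\begin{theorem}\label{th:1}
There exist positive constants $\eps_0$, $c$, $C$, depending only on $(a_0,a_1,M,\kappa)$, such that the following holds when $0<\eps\le\eps_0$ and $0\le f_0\le M\one_{\cD_0}$. Let $g$ solve \eqref{eq:ring} with datum $\av{f_0}$, and let $Y$ be its flow.

\smallskip\noindent
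{\bf (i).} \emph{Confinement.} System~\eqref{eq:VP} has a solution on $[0,c\,\eps^{-14/13}]$ with datum $f_0$. Every solution $f$ with datum $f_0$ on an interval $[0,T_*]\subset[0,c\,\eps^{-14/13}]$ satisfies, for $f_0$-almost every $z$ and all $t\le T_*$,
\begin{equation}\label{eq:conf}
|a(Z(t,z))-a(z)|\le C\,\eps^{1/13}\,(1+\eps t).
\end{equation}
{\bf (ii).} \emph{Orbital elements.} For every such solution, $f_0$-almost every $z$ and all $t\le T_*$,
\begin{equation}\label{eq:main}
|I(Z(t,z))-Y(\eps t,I(z))|+\|I_*f(t)-g(\eps t)\,m\|_{\dot W^{-1,1}}\le C\,\eps^{\frac1{13}\exp(-C\eps t)} .
\end{equation}
{\bf (iii).} \emph{Fields.} For every such solution and all $T\le\eps T_*$,
\[
\Big(\int_0^T\|E[f(\tau/\eps)]-E[g(\tau)]\|_{L^\infty}^5\dd\tau\Big)^{1/5}\le C\,(1+T)^{1/5}\,\eps^{\frac1{14}\exp(-CT)} .
\]
\end{theorem}

Proposition~\ref{p:ring} and Theorem~\ref{th:1} are proved in Section~\ref{s:proof}.

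\subsection{Optimal rate for well-prepared data}

When the datum is smooth and already constant along Kepler orbits, the convergence is strong and faster.

\begin{theorem}\label{th:2}
Let $f_0=g_0\circ I$, where $g_0\in W^{2,\infty}(\cM)$ and $0\le g_0\le M\one_{\cD_0}$. For any $T>0$ there exist positive $\eps_T$ and $C_T$ such that, if $0<\eps\le\eps_T$, every solution to \eqref{eq:VP} on $[0,T/\eps]$ with datum $f_0$ satisfies
\[
\sup_{0\le t\le T/\eps}\|f(t)-g(\eps t)\|_{L^\infty}\le C_T\,\eps ,
\]
where $g$ solves \eqref{eq:ring} with datum $g_0$.
\end{theorem}

The proof is given in Section~\ref{s:prepared}, where Remark~\ref{r:sharp} shows that the rate cannot be improved.

\subsection{Further comments}

The recoil constant $\kappa$ is absent from \eqref{eq:ring}, because a ring exerts no force on its focus. Estimate \eqref{eq:conf} is a kinetic counterpart to the Laplace--Lagrange theorem on the secular invariance of semi-major axes. It holds for almost every particle, although no resonance is excluded. The right-hand side of \eqref{eq:main} tends to zero as long as $t\le(2C\eps)^{-1}\log\log(1/\eps)$.

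Let us also say what we do not prove. The exponent $1/13$ is not claimed to be sharp. Uniqueness for \eqref{eq:VP} is neither proved nor used, since our estimates apply to all solutions in the sense of Definition~\ref{d:sol}. Finally, we do not obtain the bounds on derivatives and the pointwise decay rates that \cite{CL} provides in its symmetric setting.

Below, $\lesssim$ and $O(\cdot)$ involve constants depending only on $(a_0,a_1,M,\kappa)$, and $0<\eps\le1$. We set $\omega(d)=d\log(e+1/d)$ and use two standard facts \cite[Chapter~3]{BCD}. First, a continuous vector field with spatial modulus of continuity $C\omega$ has a unique local flow. This flow and its inverse are H\"older continuous, depend continuously on the field, and preserve any smooth volume for which the field is divergence-free. Second, by Osgood's lemma, a nonnegative nondecreasing function $D\lesssim1$ satisfies
\begin{equation}\label{eq:osgood}
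D(\tau)\lesssim\eta+\int_0^\tau\omega(D)\ \text{ on }[0,T]\qquad\Longrightarrow\qquad D(T)\lesssim\eta^{\exp(-CT)} .
\end{equation}

\section{Motion in a given force field}\label{s:given}

In this section $F$ is given. We assume that it is continuous, that $\|F\|_{L^\infty}\lesssim1$, and that it is locally log-Lipschitz in $x\neq0$, uniformly in time.

\subsection{Uniform bounds}

On $\cD$ we have $r\le4a_1$ and $|v|^2\le2/r$. At fixed $x$, writing $v=|v|\hat v$ we have $\mathrm dv=|v|\dd h\dd\hat v$. Therefore
\begin{equation}\label{eq:density}
\int_{\R^3}\one_\cD(x,v)\dd v\lesssim r^{-1/2}\,\one_{r\le4a_1}.
\end{equation}

\begin{lemma}\label{l:bounds}
A characteristic that stays in $\cD$ during an interval $J$ satisfies
\begin{equation}\label{eq:virial}
\int_J\frac{\mathrm dt}{r}\lesssim1+|J|,\qquad |x(t)-x(t')|\lesssim|t-t'|^{2/3}\quad(t,t'\in J).
\end{equation}
For almost every $z\in\cD$, the characteristic passing through $z$ at a given time does not reach $x=0$ before leaving $\cD$, either forward or backward in time.
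\end{lemma}

\begin{proof}
The first bound follows from $\ddt(x\cdot v)=2h+\frac1r+\eps\,x\cdot F$, since $x\cdot v$, $h$ and $x\cdot F$ are bounded. For the second one, note that $|\ddt(r^{1/2}x)|\le\frac32r^{1/2}|v|\le3$, and that the inverse of $x\mapsto r^{1/2}x$ is H\"older continuous with exponent $2/3$.

Finally, stop each characteristic when it leaves $\cD$ or reaches the origin. Since the flow preserves volume, the integral over $z\in\cD$ of the variation of $\log r$ during a time $T$ is at most $T\int_\cD|v|\,r^{-1}\dd x\dd v$. This is finite by \eqref{eq:density}.
\end{proof}

\subsection{Linear form of the stiff dynamics}

We recall the Kustaanheimo--Stiefel transformation \cite{KS} in a form suited to our needs. Let $\sigma_1,\sigma_2,\sigma_3$ be the Pauli matrices and $\sigma(b)=\sum_jb_j\sigma_j$, so that
\[
\sigma(b)\sigma(b')=b\cdot b'+i\,\sigma(b\wedge b'),\qquad b,b'\in\R^3 .
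\]
The Hopf map $X(u)=(u^*\sigma_ju)_{1\le j\le3}$ sends $\C^2$ onto $\R^3$, and its fibers are the circles $\{e^{i\varphi}u\}$. It satisfies $|X(u)|=|u|^2$ and $\sigma(X(u))u=|u|^2u$.

Given $(x,v)$ with $h<0$, choose $u$ such that $X(u)=x$ and set
\[
w=\tfrac12\sigma(v)u,\qquad \alpha_\pm=\frac{u\mp2i\sqrt a\,w}{\sqrt{2a}},\qquad U=(a,\alpha_+,\alpha_-).
\]
We call $U$ a lift of $(x,v)$. The product rule for $\sigma$ gives
\[
u^*w=\tfrac12x\cdot v,\quad |w|^2=\tfrac14r|v|^2,\quad u^*\sigma_jw=\tfrac12(rv_j-iL_j),\quad X(w)=\tfrac12(x\cdot v)v-\tfrac14|v|^2x .
\]
It follows that $|\alpha_\pm|=1$, so that $U\in\cP:=(0,\infty)\times\bS^3\times\bS^3$, and that
\begin{equation}\label{eq:spinor}
X(\alpha_\pm)=e_\pm,\qquad u=\sqrt{a/2}\,(\alpha_++\alpha_-),\qquad r=a\,\big(1+\operatorname{Re}(\alpha_-^*\alpha_+)\big).
\end{equation}
Thus $I$, $u$, $w$, $x$ and $r$ are smooth functions on $\cP$. Conversely, every $U\in\cP$ with $u\ne0$ is a lift. Indeed $u^*w$ is then real, $v\mapsto\sigma(v)u$ is a bijection from $\R^3$ onto $\{w:\ u^*w\in\R\}$, and $|\alpha_\pm|=1$ forces $h=-1/(2a)$.

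For unit spinors we have
\[
|X(\alpha)-X(\alpha')|^2=4(1-|\alpha^*\alpha'|^2)\ge\min_\varphi|\alpha-e^{i\varphi}\alpha'|^2 .
\]
Therefore
\begin{equation}\label{eq:lift}
\text{above any }I,I'\in\cM\text{ there are points }U,U'\in\cP\text{ with }|U-U'|\le|I-I'| .
\end{equation}

Let $\bJ U=(0,i\alpha_+,-i\alpha_-)$, which defines a skew-adjoint linear operator, and let $U_\theta=e^{\theta\bJ}U$.

\begin{lemma}\label{l:linear}
A characteristic with $h<0$ has a lift that solves
\begin{equation}\label{eq:linear}
r\,\dot U=\frac1{2\sqrt a}\,\bJ U+\eps\,\cB(U)F,\qquad r\,\dot I=\eps\,\cC(U)F .
\end{equation}
The coefficients of $\cB$ and $\cC$ are finite sums of products of a real coordinate of $u$ with a smooth function on $\cP$. In particular $|\cB|+|\cC|\lesssim r^{1/2}$ on $\cD$.
\end{lemma}

\begin{proof}
Propagate $u$ by $\dot u=\sigma(v)u/(2r)$. Then $(X(u),|u|^2)$ solves the linear system $\dot p=qv/r$, $\dot q=v\cdot p/r$. So does $(x,r)$, hence $X(u)=x$ at all times. Using $\sigma(x)u=ru$, $\sigma(v)^2=|v|^2$ and $\dot a=2a^2\eps\,v\cdot F$, we find
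\[
r\dot u=w,\qquad r\dot w=-\frac{u}{4a}+\frac{\eps}2|u|^2\sigma(F)u,\qquad r\dot a=4a^2\eps\operatorname{Re}\big(w^*\sigma(F)u\big).
\]
This gives the equation on $U$. The equation on $I$ follows, since $I(U_\theta)=I(U)$.
\end{proof}

In particular the Kepler flow, radial orbits included, is the rotation $\theta\mapsto U_\theta$ with the clock $\mathrm dt=2\sqrt a\,r\dd\theta$. By \eqref{eq:spinor} the mean of $r(U_\theta)$ over $\theta$ is $a$. Hence, for any $U$ above $I$,
\begin{equation}\label{eq:average}
\av\varphi(I)=\frac1{2\pi a}\int_0^{2\pi}(r\varphi)(U_\theta)\dd\theta,\qquad
\cV[E](I)=\frac1{2\pi a}\int_0^{2\pi}\cC(U_\theta)\,E(x(U_\theta))\dd\theta .
\end{equation}
Note that $|\cV[E]|\lesssim\|E\|_{L^\infty}$ on $\cD$.

\subsection{Elimination of oscillating terms}

The next lemma plays the role of the elimination lemmas of \cite{FR}.

\begin{lemma}\label{l:elim}
Let $F_0(\tau,x)$ be a continuous field with $\|F_0\|_{L^\infty}\lesssim1$. Assume that $(\tau,U)\mapsto\cC(U)F_0(\tau,x(U))$ is of class $C^1$ on $\cD$, with derivatives bounded by some $N\ge1$. Then there is a function $\chi(\tau,U)$ with $|\chi|\lesssim1$ such that, along lifted characteristics in $\cD$,
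\[
\ddt\big[I-\eps\chi(\eps t,U)\big]=\eps\,\cV[F_0(\eps t)](I)+\eps\,\eta,\qquad
|\eta|\lesssim r^{-1/2}\big(\|F(t)-F_0(\eps t)\|_{L^\infty}+\eps N\big).
\]
\end{lemma}

\begin{proof}
Set $\Gamma(\tau,U)=\cC(U)F_0(\tau,x)-r\,\cV[F_0(\tau)](I)$. By \eqref{eq:average}, $\theta\mapsto\Gamma(\tau,U_\theta)$ has zero mean. Define
\[
\chi(\tau,U)=\frac{\sqrt a}{\pi}\int_0^{2\pi}\theta\,\Gamma(\tau,U_\theta)\dd\theta .
\]
Then $|\chi|\lesssim1$ and $|\partial_\tau\chi|+|\mathrm d_U\chi|\lesssim N$. An integration by parts in $\theta$ gives $\mathrm d_U\chi\,(\bJ U)=2\sqrt a\,\Gamma$. With \eqref{eq:linear} we obtain the claimed identity, where
\[
\eta=\frac1r\,\cC\,(F-F_0)-\frac\eps r\,\mathrm d_U\chi\,(\cB F)-\eps\,\partial_\tau\chi .\qedhere
\]
\end{proof}

\subsection{Comparison with the Kepler motion}

We also need to locate particles on their orbits at a given physical time. A second correction, essentially that of \cite{LS}, makes the stiff part linear in that time.

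\begin{lemma}\label{l:compare}
Consider a characteristic that stays in $\cD$ during $[t_0,t_0+s]$. Let $x^0$ be the position reached after a time $s$ by the Kepler flow started from its state at $t_0$. Then
\[
|I(t_0+s)-I(t_0)|\lesssim\eps(1+s),\qquad |x(t_0+s)-x^0|\lesssim\big(\eps(1+s)^2\big)^{2/3}.
\]
\end{lemma}

\begin{proof}
The first bound follows from \eqref{eq:linear} and \eqref{eq:virial}. For the second one, set
\[
\beta(U)=\tfrac12\operatorname{Im}(\alpha_-^*\alpha_+),\qquad \zeta=e^{\beta(U)\bJ}U .
\]
By \eqref{eq:spinor}, $\partial_\theta\beta(U_\theta)=r(U_\theta)/a-1$. Thus \eqref{eq:linear} yields
\[
\dot\zeta=\frac1{2a^{3/2}}\,\bJ\zeta+O(\eps r^{-1/2}).
\]
Let $U^0$ be the lifted Kepler motion that coincides with $U$ at $t_0$. The corresponding $\zeta^0$ solves the same equation without remainder and with $a$ frozen at $a^0=a(t_0)$. Since $\bJ$ is skew-adjoint, the first bound and \eqref{eq:virial} give, at time $t_0+s$,
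\[
\delta:=|\zeta-\zeta^0|\lesssim\eps(1+s)^2 .
\]

Now let $U'=e^{-\beta(U)\bJ}\zeta^0$. On the one hand $|U'-U|=\delta$. On the other hand $U'=U^0_\vartheta$ with $\vartheta=\beta(U^0)-\beta(U)$, so the Kepler flow goes from $U^0$ to $U'$ in the time
\[
2\sqrt{a^0}\int_0^\vartheta r(U^0_\theta)\dd\theta=2(a^0)^{3/2}\big(\vartheta+\beta(U')-\beta(U^0)\big)=2(a^0)^{3/2}\big(\beta(U')-\beta(U)\big)=O(\delta).
\]
The H\"older bound in \eqref{eq:virial} holds for the Kepler flow, also across collisions by continuity. Hence $|x(U)-x^0|\lesssim\delta+\delta^{2/3}$, and we conclude since $\delta\lesssim1$.
\end{proof}

\section{Self-consistent fields}\label{s:self}

\subsection{Field estimates}

We repeatedly use the rearrangement inequality $\int p(y)q(x-y)\dd y\le\int pq$, valid for nonnegative, radial, nonincreasing $p$ and $q$.

\begin{lemma}\label{l:field}
Let $|f|\lesssim\one_\cD$.
\begin{enumerate}
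\item[(i)] The field $E=E[f]$ satisfies $\|E\|_{L^\infty}\lesssim1$ and $|E(x)-E(x')|\lesssim|x-x'|^{1/2}$. It is locally log-Lipschitz outside the origin. Moreover, when $|u|,|u'|\lesssim1$,
\[
|E(X(u))-E(X(u'))|\lesssim\omega(|u-u'|).
\]
\item[(ii)] Let $f_1,f_2\lesssim\one_\cD$ be the push-forwards of a nonnegative measure by two maps whose spatial components differ by at most $d$. Then $\|E[f_1]-E[f_2]\|_{L^\infty}\lesssim d^{1/2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Boundedness follows from \eqref{eq:density} by rearrangement. Set $k_d(\xi)=|\xi|^{-2}\min(1,d/|\xi|)$. When $|\xi_1-\xi_2|\le d$ we have $|K(\xi_1)-K(\xi_2)|\lesssim k_d(\xi_1)+k_d(\xi_2)$. Furthermore
\begin{equation}\label{eq:kd}
\int|y|^{-1/2}k_d(x-y)\dd y\lesssim\min\Big(d^{1/2},\ \frac{d}{|x|^{1/2}}\log\big(e+|x|/d\big)\Big).
\end{equation}
The first bound comes from rearrangement, and it implies the second when $d\ge|x|/2$. When $d\le|x|/2$, use $|y|\ge|x|/2$ in the region $|x-y|\le|x|/2$. Outside this region use $k_d(x-y)\lesssim d\,(|x|+|x-y|)^{-3}$ and rearrangement.

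This proves (ii), as well as the H\"older and local log-Lipschitz bounds in (i). For the last claim let $D=|u-u'|$. If $D\ge|u|/2$, then $|X(u)-X(u')|\lesssim D^2$ and the H\"older bound suffices. Otherwise $|u|$ and $|u'|$ are comparable, and we apply the second bound in \eqref{eq:kd} with $d$ a multiple of $D|u|$.
\end{proof}

Fields generated by rings have better properties.

\begin{lemma}\label{l:rings}
Let $g$, $g_1$, $g_2$ be functions on $\cM$ with $0\le g,g_1,g_2\lesssim\one_\cD$.
\begin{enumerate}
\item[(i)] We have $E[g](0)=0$. The vector field $\cV[E[g]]$ has no component along $a$, is divergence-free with respect to $m$, and has modulus of continuity $\lesssim\omega$ on $\cD$.
\item[(ii)] If $g_j\,m=(I_j)_*\mu$ for a nonnegative measure $\mu$ and two maps such that $|I_1-I_2|\le D$, then $\|E[g_1]-E[g_2]\|_{L^\infty}\lesssim\omega(D)$.
\end{enumerate}
\end{lemma}

\begin{proof}
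(i). On a non-radial orbit $\av{x/r^3}=-\av{\dot v}=0$. Hence $E[g](0)=\int\av{x/r^3}\,g\dd m=0$, the integral of $g/r^2$ being finite by \eqref{eq:density}. Since $E[g]$ is a gradient, $v\cdot E[g]$ is a time derivative along each orbit, so the component along $a$ vanishes. For $\varphi\in C^1_c(\cM)$ and $E=E[g]$,
\[
\int\cV[E]\cdot\nabla\varphi\dd m=\int E(x)\cdot\nabla_v(\varphi\circ I)\dd x\dd v=0 .
\]
The modulus of continuity follows from \eqref{eq:average}, \eqref{eq:lift} and Lemma~\ref{l:field}(i).

(ii). We may assume $D\le1/2$. Fix $x$ and set
\[
H(y)=\frac1{|x-y|^2}\min\Big(1,\ \frac{D}{|y|^{1/2}}+\frac{D|y|^{1/2}}{|x-y|}\Big).
\]
Take $U_1,U_2\in\cD$ with $|U_1-U_2|\le D$. Denote by $y_j$ their positions, and by $p_j=|y_j|/a(U_j)$ their weights in \eqref{eq:average}. We claim that
\begin{equation}\label{eq:pointwise}
|p_1K(x-y_1)-p_2K(x-y_2)|\lesssim p_1H(y_1)+p_2H(y_2).
\end{equation}
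Suppose that the minimum defining $H(y_1)$ is less than a small constant. Then $D$ is small compared with $|u_1|=|y_1|^{1/2}$, so that $|y_1-y_2|+|p_1-p_2|\lesssim D|y_1|^{1/2}$. Also $|y_1-y_2|\le|x-y_1|/2$, and \eqref{eq:pointwise} follows from the mean value theorem. The same holds with $y_2$ in place of $y_1$. In the remaining case both minima are bounded from below, and the triangle inequality suffices.

Apply \eqref{eq:pointwise} to the rotated points $(U_j)_\theta$, with $U_j$ given by \eqref{eq:lift}, and average over $\theta$. This bounds the difference of the fields created at $x$ by the rings $I_1$ and $I_2$ by a multiple of $\av H(I_1)+\av H(I_2)$. Integrating with respect to $\mu$ and using \eqref{eq:density}, we get
\[
|E[g_1](x)-E[g_2](x)|\lesssim\int_{|y|\le4a_1}|y|^{-1/2}H(y)\dd y .
\]
By rearrangement, the regions $|y|\le D^2$ and $|x-y|\le D^2$ contribute $O(D)$. Elsewhere
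\[
|y|^{-1/2}H(y)\le D\big(|y|^{-1}|x-y|^{-2}+|x-y|^{-3}\big)\lesssim D\big(|y|^{-3}+|x-y|^{-3}\big),
\]
which contributes $O(D\log(1/D))$.
\end{proof}

\subsection{Phase mixing without regularity}

\begin{lemma}\label{l:mixing}
If $|f|\lesssim\one_\cD$, then
\[
\int_\R\big\|E\big[f\circ\Phi_{-s}-\av f\big]\big\|_{L^\infty}^5\dd s\lesssim1 .
\]
\end{lemma}

\begin{proof}
Let $\rho(s,x)$ be the integral of $f\circ\Phi_{-s}-\av f$ over $v$. We first show that
\begin{equation}\label{eq:L2}
\int_\R\int_{\R^3}r^{1/2}\,|\rho(s,x)|^2\dd x\dd s\lesssim\|f\|_{L^2}^2 .
\end{equation}
The frequency $n=a^{-3/2}$ is a first integral, and on $\cD$ it ranges over an interval $[n_-,n_+]\subset(0,\infty)$. The maps $\vartheta\mapsto\Phi_{\vartheta/n}$ define a volume-preserving action of the circle on $\cD$. Hence there is an orthogonal decomposition in $L^2(\cD)$,
\[
f-\av f=\sum_{k\ne0}f_k,\qquad f_k\circ\Phi_s=e^{ikns}f_k .
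\]
By density it is enough to prove \eqref{eq:L2} for finite sums. At fixed $x$, use $n$ and $\hat v$ as velocity coordinates. Then
\[
\rho(s,x)=\sum_{k\neq0}\int e^{-ikns}q_k(n,x)\dd n,\qquad
q_k=\Big|\frac{\mathrm dh}{\mathrm dn}\Big|\,|v|\int_{\bS^2}f_k(x,|v|\hat v)\dd\hat v ,
\]
where $q_k$ is set to zero when $n\notin[n_-,n_+]$ or $h+1/r<0$. Since $|v|\lesssim r^{-1/2}$, the Cauchy--Schwarz inequality gives
\[
\int|q_k|^2\dd n\lesssim r^{-1/2}\int|f_k|^2\dd v .
\]
Now $\rho(\cdot,x)$ is the Fourier transform of $Q(\xi)=\sum_k|k|^{-1}q_k(\xi/k,x)$. For a given $\xi$, only the indices such that $\xi/k\in[n_-,n_+]$ contribute, and the sum of $1/|k|$ over them is at most $1+\log(n_+/n_-)$. Therefore
\[
\int|Q|^2\dd\xi\lesssim\sum_k\int|q_k(\xi/k,x)|^2\,\frac{\mathrm d\xi}{|k|}=\sum_k\int|q_k|^2\dd n .
\]
Plancherel's theorem and an integration in $x$ yield \eqref{eq:L2}.

Set $R(s)=\|r^{1/4}\rho(s)\|_{L^2}$, and recall that $|\rho|\lesssim r^{-1/2}$. Splitting the convolution at distance $\lambda$ and using rearrangement, we find
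\[
|K\star\rho(s)|(x)\lesssim\lambda^{1/2}+R(s)\Big(\int_{|x-y|\ge\lambda}\frac{\mathrm dy}{|y|^{1/2}|x-y|^4}\Big)^{1/2}\lesssim\lambda^{1/2}+\lambda^{-3/4}R(s).
\]
Optimizing in $\lambda$ gives $\|K\star\rho(s)\|_{L^\infty}^5\lesssim R(s)^2$, and \eqref{eq:L2} concludes the proof.
\end{proof}

\subsection{The slow dynamics}

We now apply Lemmas~\ref{l:elim} and~\ref{l:mixing} on windows of length
\[
\ell=\eps^{-5/13},\qquad\text{chosen so that}\qquad \ell^{-1/5}=(\eps\ell^2)^{1/3}=\eps^{1/13}.
\]

\begin{proposition}\label{p:slow}
Let $f$ be a solution to \eqref{eq:VP} on $[0,T_*]$ with $f\le M\one_\cD$, and set $\bar E(t)=E[\av{f(t)}]$. On any interval $J\subset[0,T_*]$ of length at most $\ell$,
\begin{equation}\label{eq:window}
\|E[f]-\bar E\|_{L^5(J;L^\infty)}\lesssim1 .
\end{equation}
Moreover, any characteristic that stays in $\cD$ during $[t_1,t_2]\subset[0,T_*]$ satisfies
\begin{equation}\label{eq:slow}
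\Big|I(t_2)-I(t_1)-\eps\gamma\int_{t_1}^{t_2}\cV[\bar E(t)](I(t))\dd t\Big|\lesssim\eps^{1/13}\big(1+\eps(t_2-t_1)\big).
\end{equation}
In particular the same bound holds for $|a(t_2)-a(t_1)|$.
\end{proposition}

\begin{proof}
By Lemma~\ref{l:field}, the results of Section~\ref{s:given} apply to $F=F[f]$. Let $t_0=\min J$ and $t=t_0+s\in J$. The densities $f(t)$ and $f(t_0)\circ\Phi_{-s}$ are the push-forwards of $f_0$ by $Z(t,\cdot)$ and $\Phi_s\circ Z(t_0,\cdot)$. Hence Lemma~\ref{l:compare} and Lemma~\ref{l:field}(ii) give
\[
\|E[f(t)]-E[f(t_0)\circ\Phi_{-s}]\|_{L^\infty}\lesssim(\eps\ell^2)^{1/3}=\ell^{-1/5}.
\]
Likewise, Lemma~\ref{l:compare} and Lemma~\ref{l:rings}(ii) give
\begin{equation}\label{eq:frozen}
\|\bar E(t)-\bar E(t_0)\|_{L^\infty}\lesssim\omega(\eps\ell)\lesssim\ell^{-1/5}.
\end{equation}
Together with Lemma~\ref{l:mixing} applied to $f(t_0)$, these two bounds prove \eqref{eq:window}.

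Let $F_0$ be a mollification of $\gamma\bar E(t_0)$ at scale $\eps$. By Lemma~\ref{l:field}(i),
\[
\|F_0-\gamma\bar E(t_0)\|_{L^\infty}\lesssim\eps^{1/2}\le\ell^{-1/5},\qquad\|\nabla F_0\|_{L^\infty}\lesssim\eps^{-1/2}.
\]
Since $\bar E(t)$ vanishes at the origin, \eqref{eq:window} also controls the recoil term in $F$. With \eqref{eq:frozen} we obtain $\|F-F_0\|_{L^5(J;L^\infty)}\lesssim1$. Consider a characteristic that stays in $\cD$ during $J$, and apply Lemma~\ref{l:elim} with $N$ of order $\eps^{-1/2}$. By H\"older's inequality and \eqref{eq:virial}, we have $\|r^{-1/2}\|_{L^{5/4}(J)}\lesssim\ell^{4/5}$ and $\|r^{-1/2}\|_{L^1(J)}\lesssim\ell$. Therefore
\[
\int_J|\eta|\dd t\lesssim\ell^{4/5}+\eps^{1/2}\ell\lesssim\ell^{4/5}.
\]
Replacing $\cV[F_0]$ with $\gamma\cV[\bar E(t)]$ costs $O(\ell^{-1/5})$ at each time, and the boundary terms $\eps\chi$ are $O(\eps)$. So, on one window, the left-hand side of \eqref{eq:slow} is $O(\eps\ell^{4/5})$. Splitting $[t_1,t_2]$ into at most $1+(t_2-t_1)/\ell$ windows proves \eqref{eq:slow}. The last claim follows from Lemma~\ref{l:rings}(i).
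\end{proof}

\subsection{From characteristics to densities}

Fix $0\le f_0\le M\one_{\cD_0}$. An \emph{approximate solution with defect $\eta$} on $[0,T]$ is a measurable family of continuous curves $\tau\mapsto I_1(\tau,z)\in\cD$, defined for $f_0$-almost every $z$ and starting from $I(z)$, with two properties. First, $I_1(\tau,\cdot)_*f_0=g_1(\tau)\,m$ with $g_1\le M$. Second, for $f_0$-almost every $z$ and all $\tau\le T$,
\[
\Big|I_1(\tau,z)-I(z)-\gamma\int_0^\tau\cV\big[E[g_1(\tau')]\big](I_1(\tau',z))\dd\tau'\Big|\le\eta .
\]

\begin{proposition}\label{p:stab}
Two approximate solutions $I_1$, $I_2$ on $[0,T]$, with defects at most $\eta$, satisfy
\[
\operatorname*{ess\,sup}_z\ \sup_{\tau\le T}|I_1(\tau,z)-I_2(\tau,z)|\lesssim\eta^{\exp(-CT)} .
\]
\end{proposition}

\begin{proof}
Let $D(\tau)$ be the left-hand side with $T$ replaced by $\tau$. By the two parts of Lemma~\ref{l:rings}, at time $\tau$,
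\[
\big|\cV[E[g_1]](I_1)-\cV[E[g_2]](I_2)\big|\lesssim\omega(|I_1-I_2|)+\|E[g_1]-E[g_2]\|_{L^\infty}\lesssim\omega(D(\tau)).
\]
We conclude with \eqref{eq:osgood}.
\end{proof}

\subsection{Proofs of Proposition~\ref{p:ring} and Theorem~\ref{th:1}}\label{s:proof}

\subsubsection*{Confinement}
Let $\cD_1=\{2a_0/3\le a\le a_1+a_0/3\}$. Choose $c$ and $\eps_0$ so small that the bound on $|a(t_2)-a(t_1)|$ in Proposition~\ref{p:slow} is at most $a_0/3$ when $t_2-t_1\le c\,\eps^{-14/13}$.

Let $f$ be a solution on $[0,T_*]$, with $T_*\le c\,\eps^{-14/13}$. By Definition~\ref{d:sol} it is supported in some compact range of $a$. Lemmas~\ref{l:field} and~\ref{l:bounds}, applied in this range, show that $|\dot a|$ is bounded in $L^2(0,T_*)$, uniformly over its characteristics. Hence there is a $\delta>0$, possibly depending on $f$, with the following property: if $f$ is supported in $\cD_1$ up to time $t$, then it is supported in $\cD$ up to time $\min(t+\delta,T_*)$. Proposition~\ref{p:slow} then shows that it is in fact supported in $\cD_1$ up to that time. By induction $f\le M\one_{\cD_1}$ on $[0,T_*]$, and \eqref{eq:conf} holds.

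\subsubsection*{Existence}
In view of the previous step, it suffices to show that a datum $0\le f_*\le M\one_{\cD_1}$ gives rise to a solution on $[0,1]$ when $\eps_0$ is small, and to iterate. For $k\ge1$, let $f^k$ be the push-forward of $f_*$ by the flow of \eqref{eq:char} with the delayed force
\[
F^k(t)=F\big[f^k(\max(t-1/k,0))\big].
\]
This is well defined by induction over intervals of length $1/k$. Indeed, as long as $f^k\le M\one_\cD$, Lemmas~\ref{l:bounds} and~\ref{l:compare} show that almost all characteristics avoid the origin and that $a$ varies by $O(\eps)$ along them. So they remain in $\cD$. By Lemma~\ref{l:field} and \eqref{eq:virial}, the $F^k$ are uniformly bounded, uniformly H\"older continuous in $(t,x)$, and have a common local log-Lipschitz modulus outside the origin.

A subsequence thus converges locally uniformly to a field $F$ with the same properties. Almost every characteristic of $F$ issued from $\cD_1$ avoids the origin and stays in $\cD$. By uniqueness, it is the limit of the corresponding characteristics of $F^k$. Hence $f^k(t)$ converges to the push-forward $f(t)$ of $f_*$ by the flow of $F$, weakly-$*$ in $L^\infty(\cD)$. Since $K(x-\cdot)\in L^1(\cD)$, we get $F(t)=F[f(t)]$. This completes the proof of Theorem~\ref{th:1}(i).

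\subsubsection*{The ring equation}
Let $T\le\eps T_*$ and $I^\eps(\tau,z)=I(Z(\tau/\eps,z))$. The push-forward of $f_0$ by $I^\eps(\tau,\cdot)$ is $\av{f(\tau/\eps)}\,m$. By Proposition~\ref{p:slow}, $I^\eps$ is an approximate solution on $[0,T]$ with defect $O(\eps^{1/13}(1+T))$.

Fix $T$, a sequence $\eps_j\to0$ and corresponding solutions. By Proposition~\ref{p:stab}, the $I^{\eps_j}$ converge uniformly to some $I^0$. The bound on densities passes to the limit, so that $I^0(\tau,\cdot)_*f_0=g(\tau)\,m$ with $g\le M$. The fields converge uniformly by Lemma~\ref{l:rings}(ii), hence $I^0$ has defect zero. Its curves are uniformly Lipschitz, so the same lemma shows that $E[g]$ is continuous in time.

By Lemma~\ref{l:rings}(i), $\gamma\cV[E[g]]$ has a unique flow $Y$, which preserves $a$ and $m$. Necessarily $I^0(\tau,z)=Y(\tau,I(z))$. Thus $g$ solves \eqref{eq:ring} on $[0,T]$ with datum $\av{f_0}$. Conversely, any solution with this datum has a flow that preserves $a$ and $m$, and so defines an approximate solution with defect zero. Uniqueness then follows from Proposition~\ref{p:stab}. Since $T$ is arbitrary and we may take $f_0=g_0$, Proposition~\ref{p:ring} is proved.

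\subsubsection*{Error bounds}
Apply Proposition~\ref{p:stab} to $I^\eps$ and $I^0$ with $T=\eps t$. Since $(1+T)^{\exp(-CT)}\lesssim1$, this bounds the first term in \eqref{eq:main}. For the second one, note that for any Lipschitz function $\varphi$ on $\cM$,
\[
\int\varphi\dd\big(I_*f(t)-g(\eps t)\,m\big)=\int\big[\varphi(I(Z(t,z)))-\varphi(Y(\eps t,I(z)))\big]f_0(z)\dd z ,
\]
and that $\|f_0\|_{L^1}\lesssim1$. This proves (ii).

Finally, summing \eqref{eq:window} over windows gives
\[
\int_0^T\|E[f(\tau/\eps)]-\bar E(\tau/\eps)\|_{L^\infty}^5\dd\tau\lesssim\eps+T/\ell\le(1+T)\,\eps^{5/13}.
\]
The difference $\bar E(\tau/\eps)-E[g(\tau)]$ is controlled by (ii) and Lemma~\ref{l:rings}(ii), using $\omega(D)\lesssim D^{13/14}$ for $D\lesssim1$. This proves (iii). \qed

\section{Well-prepared data: proof of Theorem~\ref{th:2}}\label{s:prepared}

In this section constants may also depend on $T$ and $\|g_0\|_{W^{2,\infty}}$.

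\subsection{Uniform bounds on derivatives}

The field $E[g]$ is in general not Lipschitz at the origin. The spinor variables compensate for this.

\begin{lemma}\label{l:reg}
On $[0,T]$, $g(\tau)$ is bounded in $W^{2,\infty}(\cM)$ and $\partial_\tau g(\tau)$ is bounded in $W^{1,\infty}(\cM)$. Moreover $F_0=\gamma E[g]$ satisfies the assumptions of Lemma~\ref{l:elim} with $N\lesssim1$.
\end{lemma}

\begin{proof}
Since $Y(\tau,\cdot)^{-1}$ is H\"older continuous, $g(\tau)$ is bounded in $C^{0,\nu}$ for some $\nu\in(0,1)$. Assume that it is bounded in $C^{k,\nu}$, with $k=0$ or $k=1$, and let $\rho=\int g\dd v$. For $r\le a_0/2$, write $v=r^{-1/2}b\,\hat v$ with $b=\sqrt{2-r/a}$, and $\hat x=x/r$. Then
\[
\rho(x)=r^{-1/2}\int_{a_0}^{a_1}\!\!\int_{\bS^2}g(I)\,b\dd\hat v\,\frac{\mathrm da}{2a^2},\qquad
L=r^{1/2}b\,\hat x\wedge\hat v,\qquad A=b^2\big(\hat x-(\hat x\cdot\hat v)\hat v\big)-\hat x .
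\]
Here $b\ge1$, so at fixed $(a,\hat v)$ the derivatives of order $j$ of $b$ and $I$ with respect to $x$ are $O(r^{-j})$. Consequently $\lambda^{1/2}\rho(\lambda\,\cdot)$ is bounded in $C^{k,\nu}(\{1/4\le|x|\le4\})$, uniformly for small $\lambda$. The same is true for $\lambda$ of order one, since $I$ is smooth away from the origin.

By Lemmas~\ref{l:field} and~\ref{l:rings}, $|E[g](x)|\lesssim r^{1/2}$. Thus $\lambda^{-1/2}E[g](\lambda\,\cdot)$ is bounded on the same annulus. It is curl-free, with divergence $-4\pi\lambda^{1/2}\rho(\lambda\,\cdot)$. By interior Schauder estimates it is bounded in $C^{k+1,\nu}(\{1/2\le|x|\le2\})$.

Let $\Psi(u)$ be the product of $E[g](X(u))$ with a real coordinate of $u$. We have shown that $\mu^{-2}\Psi(\mu\,\cdot)$ is bounded in $C^{k+1,\nu}$ on a fixed annulus around $|u|=1$, uniformly for $0<\mu\lesssim1$. Hence, on bounded sets, $\Psi$ is bounded in $C^{1,\nu}$ if $k=0$ and in $W^{2,\infty}$ if $k=1$. By the structure of $\cC$ in Lemma~\ref{l:linear}, the same holds for $U\mapsto\cC(U)E[g](x(U))$. It also holds for $\cV[E[g]]$, by \eqref{eq:average} and because $U\mapsto I$ has smooth local sections. Therefore it holds for $Y^{-1}$ and for $g$.

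Applying this with $k=0$ and then with $k=1$ gives the bound on $g$. The bound on $\partial_\tau g$ follows from \eqref{eq:ring}. First-order derivatives are continuous in $\tau$ by interpolation, and $\partial_\tau E[g]=E[\partial_\tau g]$ is bounded and continuous. This proves the last claim.
\end{proof}

\subsection{Asymptotics}

Take $\eps_T$ small enough for Theorem~\ref{th:1} to apply on $[0,T/\eps]$, and set
\[
d(t)=\sup_{t'\le t}\|f(t')-g(\eps t')\|_{L^\infty}.
\]
Both $f(t)$ and $g(\eps t)$ vanish outside $\cD_1$. If $\eps_T$ is small, Proposition~\ref{p:slow} and Lemma~\ref{l:bounds} show that the characteristic through almost any point of $\cD_1$ at time $t$ exists on $[0,t]$ and stays in $\cD$. We work along such a characteristic.

Apply Lemma~\ref{l:elim} with $F_0=\gamma E[g]$. Since $E[g](0)=0$ we have $F-F_0=F[f-g]$, whose supremum norm is $O(d)$ by Lemma~\ref{l:field} and linearity. The corrected slow variable $\tilde I=I-\eps\chi$ therefore satisfies
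\[
|\tilde I-I|\lesssim\eps,\qquad\frac{\mathrm d\tilde I}{\mathrm dt}=\eps\gamma\,\cV[E[g]](I)+O\big(\eps\,r^{-1/2}(d+\eps)\big).
\]
Extend $g$ to a neighborhood of $\cM$ in $\R^7$ by radial projection onto the two spheres. By Lemma~\ref{l:reg}, evaluating $\partial_\tau g$ and $\nabla g$ at $I$ instead of $\tilde I$ costs $O(\eps)$. Hence \eqref{eq:ring} gives
\[
\Big|\ddt\,g(\eps t,\tilde I)\Big|\lesssim\eps\,r^{-1/2}(d+\eps).
\]
Meanwhile $f$ is constant along the characteristic, and equal to $g_0(I(0))$. We integrate in time, use the Cauchy--Schwarz inequality and \eqref{eq:virial}, and take the supremum over characteristics. For $t\le T/\eps$ this yields
\[
d(t)^2\lesssim\eps^2+\eps\int_0^td(t')^2\dd t' .
\]
Gr\"onwall's lemma concludes the proof of Theorem~\ref{th:2}. \qed

\begin{remark}\label{r:sharp}
The rate is optimal. Let $g_0=\varphi(a)$ be smooth and not identically zero. It is a stationary solution of \eqref{eq:ring}, and $E[g_0]=\nabla\phi$ with $\phi$ radial and strictly decreasing. Theorem~\ref{th:2} gives $F=\gamma\nabla\phi+O(\eps)$. Since $\dot a=2a^2\eps\,v\cdot F$, at a fixed time $t$ we have along characteristics
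\[
f-g_0=\varphi(a(0))-\varphi(a(t))=-2\eps\gamma\,a(0)^2\varphi'(a(0))\big[\phi(x(t))-\phi(x(0))\big]+O(\eps^2).
\]
As $\eps\to0$ the bracket tends to its value along the Kepler flow. For small $t>0$ this value is nonzero on an open set of initial points where $\varphi'(a)\ne0$.
\end{remark}

\end{document}
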